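\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}

\title{Public Signals and Sparse Coarse Correlated Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much correlation an efficient algorithm needs to find an equilibrium of a two-player game with $N$ actions per player. Correlation is measured by sparsity, the number of product distributions in a mixture with arbitrary weights. Sparsity one corresponds to the PPAD-complete problem of finding a Nash equilibrium. The best known polynomial-time guarantee for an $\eps$-coarse correlated equilibrium is $O(\min\{N,1/\eps\})$. We give a deterministic polynomial-time algorithm that achieves sparsity $O(\log^5N)$, even when $\eps$ is exponentially small in $N$. High precision therefore does not force polynomial sparsity. The proof rests on a compression theorem: a mixture taken along a slowly moving path of strategy profiles can be replaced by a sparse one with the same marginals and no less welfare.
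\end{abstract}

\section{Introduction}

Two strategic agents are easier to coordinate with a mediator than without one. Finding a Nash equilibrium is computationally hard, while a distribution of play that both agents would accept in advance can be found by linear programming. The price is correlation. The linear program may pair every action of one player with its own response by the other, so that the mediator has to dictate play in full.

Many coordination devices are cruder. A platform may announce one of a few regimes and leave the participants to randomize independently within it. The resulting distribution is a mixture of a few product distributions, and the number of components is called its \emph{sparsity}. The same quantity arises in learning, where $T$ rounds of independent play generate a mixture of $T$ products.

Existence is never an issue, since a Nash equilibrium has sparsity one. The issue is computation, and it is sharpest at high precision. For an $\eps$-coarse correlated equilibrium ($\eps$-CCE) of an $N\times N$ game, the best known polynomial-time guarantee is $O(1/\eps)$ components \citep{sparse2026}. At $\eps=1/N$, this is no better than the bound $N$ that every distribution satisfies. We address the following question:
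\begin{quote}
\emph{Can a high-precision coarse correlated equilibrium of a two-player game be computed in polynomial time with far fewer components than there are actions?}
\end{quote}

The answer is yes, and the saving is exponential. Our main result (Theorem~\ref{th:main}) computes an $\eps$-CCE of sparsity
$$O\Big(\log N\cdot\big(\log N+\log\log(1/\eps)\big)^4\Big)$$
in time polynomial in the size of the game and $\log(1/\eps)$. Thus a public signal with polylogarithmically many values is enough to remove the computational barrier faced by Nash equilibrium.

We start from an idea of \citet{sw2026}. They show that uniqueness of a pure CCE is certified by a single inequality: a weighted sum of the players' gains from moving to a fixed profile, which they call the local potential, has the same strict sign at every other profile. We use the local potential in the opposite direction. We search for a profile at which it is bounded away from zero, a search that must fail, and the evidence accumulated along the way is an approximate equilibrium. If we always test the remaining candidate that is closest to uniform, the tested profiles form a path whose total quadratic movement is only $O(\log N)$.

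The path has polynomially many points, so the equilibrium it produces need not be sparse. Our second result (Theorem~\ref{th:compress}) repairs this. With two players, the payoffs from deviating depend only on the marginals, and so we may re-correlate play in any way that keeps the marginals and does not lower weighted welfare. We show that on a stretch of the path with little movement, all the benefit of correlation can be recovered from a single rectangle of action profiles. Each such stretch then collapses to three product distributions.

\paragraph{Roadmap.} Section~\ref{sec:model} defines sparsity and the local potential. Section~\ref{sec:compress} presents the compression theorem. Section~\ref{sec:main} constructs the path and proves the main result. Section~\ref{sec:ext} describes the limits of the method and the questions it leaves open.

\paragraph{Related literature.}
CCE goes back to \citet{hannan1957} and \citet{mv1978}. Sparse equilibria were introduced by \citet{fgk2023} to prove lower bounds for learning in Markov games, and \citet{pr2024} developed this approach for games of incomplete information. For two-player normal-form games, \citet{aks2024a} show that nontrivial sparsity is hard to attain if the CCE must also approximately maximize welfare. \citet{aks2024b} give sum-of-squares lower bounds for sparse correlated equilibria. These results leave open the case of a CCE with no further requirement, apart from sparsity one, where the problem is PPAD-complete at inverse-polynomial accuracy \citep{cdt2009}.

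The closest work is \citet{sparse2026}. It shows that, for every fixed sparsity, computing a CCE to inverse-polynomial accuracy is PPAD-complete with three players, and it gives the two-player algorithm with sparsity $O(1/\eps)$ mentioned above. Optimistic no-regret dynamics attain this rate up to logarithmic factors \citep{dfg2021}. To our knowledge, no polynomial-time algorithm was known to guarantee sparsity $N^{o(1)}$ at accuracy $1/N$. Sparsity differs from support size \citep{bbp2014,sjfr2026}, since a single product distribution may have full support.

We borrow three things from \citet{sw2026}: the local potential with its player weights, the use of additive payoff shifts to normalize a game around a profile, and the insight behind their extremality result that randomization leaves room to re-correlate play. They do not study sparsity or computation. Refuting a dual solution by its own product distribution is due to \citet{hs1989} and \citet{nm1990}, and was made algorithmic by \citet{pr2008}.

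Finally, several of our tools are standard. Choosing the maximum-entropy point consistent with all earlier constraints is the totally corrective rule from boosting \citep{kw1999,wlr2006}. Adding a small logarithmic barrier to entropy appears in \citet{bcl2018}. The compression theorem uses the dyadic chaining of \citet{rademacher1922} and \citet{menchoff1923}, together with Grothendieck's inequality in the algorithmic form of \citet{an2006}.

\section{Games and Mixtures}\label{sec:model}

A game is a pair of rational matrices $A,B\in[0,1]^{N\times N}$, with $N\ge2$. Player~1 chooses a row $i$ and receives $A_{ij}$. Player~2 chooses a column $j$ and receives $B_{ij}$. Equal numbers of actions can be arranged by duplication.

For vectors $u,v$, let $u\times v$ be the matrix with entries $u_iv_j$. For matrices $M$ and $\mu$, write $M(\mu)=\sum_{ij}M_{ij}\mu_{ij}$ and $M(u,v)=M(u\times v)$. We identify an action $i$ with the unit vector $\delta_i$. Inequalities between vectors are coordinatewise, and $|u|$ denotes the total mass of a nonnegative vector or matrix.

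Let $\mu$ be a distribution over action profiles with marginals $X$ and $Y$. The players' regrets are
$$
r_1(\mu)=\underbrace{\max_i A(i,Y)}_{\text{best fixed action}}-\underbrace{A(\mu)}_{\text{following }\mu}
\qquad\text{and}\qquad
r_2(\mu)=\max_j B(X,j)-B(\mu).
$$
Both are convex in $\mu$ and lie in $[-1,1]$. We call $\mu$ an \textbf{$\eps$-CCE} if both are at most $\eps$.

The distribution $\mu$ is \textbf{$k$-sparse} if it is given as
$$\mu=\sum_{c=1}^k\lambda_c\,x^c\times y^c,$$
where $x^c,y^c$ are mixed strategies and the weights $\lambda_c\ge0$ sum to one. The weights need not be equal. Conditioning on the row shows that every distribution is $N$-sparse.

\medskip
Fix a weight $\gamma\in[0,1]$ and let $W=\gamma A+(1-\gamma)B$ be \textbf{weighted welfare}. The \textbf{local potential} at a mixed profile $z=(x,y)$ is
\begin{equation}\label{eq:phi}
\Phi_z(\mu)=\gamma A(x,Y)+(1-\gamma)B(X,y)-W(\mu).
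\end{equation}
It adds up the weighted gains from unilateral deviations to $x$ and to $y$. Up to sign, it is the expectation of the local potential of \citet{sw2026}, taken at a mixed profile. It is affine in $z$ and linear in $\mu$, and its maximum over $z$ is the \textbf{weighted regret}
$$R_\gamma(\mu)=\gamma r_1(\mu)+(1-\gamma)r_2(\mu)=\max_z\Phi_z(\mu).$$

In~\eqref{eq:phi}, correlation enters only through the last term. Hence $R_\gamma(\mu')\le R_\gamma(\mu)$ whenever $\mu'$ has the same marginals as $\mu$ and $W(\mu')\ge W(\mu)$. The next section is about finding a sparse $\mu'$ with these two properties.

\section{Compressing Mixtures along Slow Paths}\label{sec:compress}

To see when compression is possible, consider actions $0,1,\ldots,k$. Welfare equals $1$ at the profiles $(t,t)$ with $t\ge1$ and equals $0$ elsewhere. In regime $t$, the players independently choose action $t$ with probability $p\le1/2$ and action $0$ otherwise. The uniform mixture of the $k$ regimes has welfare $p^2$, and each of its marginals puts weight $p/k$ on every nonzero action.

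Here is another distribution with the same marginals. Put weight $p/k$ on $(1,1)$, and pair every other nonzero action of either player with the opponent's action $0$. Put the remaining weight on $(0,0)$. This distribution is $3$-sparse and has welfare $p/k$. It is at least as good as the mixture exactly when $kp\le1$.

Thus one rectangle, used at full strength, can replace many regimes that each use their own rectangle weakly. What matters is the total movement $kp$ along the sequence of regimes. We now define the appropriate general measure of movement.

For nonnegative vectors, let
$$D(u,u')=\sum_i\frac{(u_i-u_i')^2}{u_i+u_i'},$$
with $0/0=0$. For profiles $z=(x,y)$ and $z'=(x',y')$, let $D(z,z')=D(x,x')+D(y,y')$. The definition below uses a small absolute constant $\kappa>0$, fixed in Appendix~\ref{app:block}.

\begin{definition}\label{def:path}
The \emph{variation} of a path of mixed profiles $z_1,\ldots,z_T$ is
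$$V=\max_{t_0<t_1<\cdots<t_k}\ \sum_{l=1}^kD(z_{t_{l-1}},z_{t_l}),$$
where the maximum is over all subsequences. A finite mixture $\mu=\sum_\omega\lambda_\omega\,x^\omega\times y^\omega$ \emph{follows} the path if each $\omega$ is assigned a time $t(\omega)$ such that
$$\Big(1-\frac\kappa N\Big)z_{t(\omega)}\ \le\ (x^\omega,y^\omega)\ \le\ \Big(1+\frac\kappa N\Big)z_{t(\omega)}.$$
\end{definition}

In the example, $V=4p(k-1)$. Note that the definition places no restriction on the weights $\lambda_\omega$.

\begin{theorem}\label{th:compress}
Let $W$ be any matrix and let $\mu$ follow a path of length $T$ and variation $V$. Given these data in rational form, one can compute in deterministic polynomial time a distribution $\mu'$ that has the same marginals as $\mu$, satisfies $W(\mu')\ge W(\mu)$, and has sparsity $O\big(1+V\log^4(2T)\big)$.
\end{theorem}

The first ingredient generalizes the role of action $0$ in the example. Given a reference profile $(\bar x,\bar y)$, define the \textbf{excess}
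\begin{equation}\label{eq:excess}
E_{ij}=W_{ij}-W(i,\bar y)-W(\bar x,j)+W(\bar x,\bar y).
\end{equation}
It differs from $W$ by a function of $i$ plus a function of $j$. Hence $W(\mu')-W(\mu)=E(\mu')-E(\mu)$ for distributions with the same marginals. Moreover, $E(u,\bar y)=E(\bar x,v)=0$ for all vectors $u,v$.

By a \textbf{rectangle} we mean a matrix $u\times v$ with $u,v\ge0$. The reference profile lets us complete a small rectangle to a sparse distribution at no cost in excess.

\begin{lemma}\label{lm:complete}
Let $X,Y$ be mixed strategies with $X\ge\frac34\bar x$ and $Y\ge\frac34\bar y$. Let $f$ be a rectangle whose row and column marginals satisfy $f_1\le X/3$ and $f_2\le Y/3$. Then there is a $3$-sparse distribution $\mu'$ with marginals $X,Y$ and $E(\mu')=E(f)$.
\end{lemma}

\begin{proof}
Put $c=(1-|f|)/2$ and
$$\mu'=f+(X-f_1-c\bar x)\times\bar y+\bar x\times(Y-f_2-c\bar y).$$
Since $X-f_1\ge\frac23X\ge\frac12\bar x$ and $c\le\frac12$, the second term is a rectangle. The same holds for the third. The row marginal is $X+(1-|f|-2c)\bar x=X$, and the column marginal is $Y$ by symmetry. The last two terms have zero excess.
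\end{proof}

It remains to find a reference profile and one rectangle whose excess is at least that of the whole mixture. This is possible when the variation is small.

\begin{proposition}\label{pr:block}
Let $L\ge1$ be an integer. Suppose that $\mu$ follows a path of length $2^L$ with
$$V\le\tau_L:=\frac{\kappa^2}{1728\,L^4}.$$
Then one can compute in deterministic polynomial time a $3$-sparse $\mu'$ with the same marginals as $\mu$ and $W(\mu')\ge W(\mu)$.
\end{proposition}

The proof is in Appendix~\ref{app:block}; we describe its logic here. The probability of an action can change in two ways. It can jump by a large factor, as in the example, or it can oscillate slightly around a stable level. For each action, we split time into dyadic intervals on which it only oscillates. The actions that need no splitting carry almost all the mass and form the reference profile. The remaining pieces have small total mass, because each jump uses up variation.

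The excess of the mixture is then a sum of contributions from these pieces. Oscillations could generate many different patterns of correlation within one piece, but Grothendieck's inequality replaces them with a single pattern of signs. Each contribution is thereby bounded by the excess of a rectangle. Since the pieces are small, the best rectangle can be scaled up enough to exceed the entire sum.

\begin{proof}[Proof of Theorem~\ref{th:compress}]
Let $L=\lceil\log_2(2T)\rceil$. Split the path greedily into consecutive blocks, extending each block as long as its variation is at most $\tau_L$. Variation is a longest-path problem in an acyclic graph, so this takes polynomial time.

Every block but the last, together with the first point of the next block, has variation above $\tau_L$. These extended blocks overlap only at their endpoints, so their variations sum to at most $V$. There are therefore at most $1+V/\tau_L$ blocks.

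Pad each block to length $2^L$ by repeating its last point, which does not change its variation. For each block of positive weight, apply Proposition~\ref{pr:block} to the mixture conditioned on $t(\omega)$ lying in that block. Averaging the results with the blocks' weights preserves the marginals, does not lower $W$, and uses at most $3(1+V/\tau_L)$ products.
\end{proof}

\section{Sparse Coarse Correlated Equilibria}\label{sec:main}

We can now state the main result. The accuracy $\eps\le1/4$ is taken to be a power of $1/2$, which is without loss of generality.

\begin{theorem}\label{th:main}
There is a deterministic algorithm that, given an $N\times N$ game and $\eps$, outputs an $\eps$-CCE of sparsity
$$O\Big(\log N\cdot\big(\log N+\log\log(1/\eps)\big)^4\Big).$$
Its running time is polynomial in the encoding length of the game and $\log(1/\eps)$.
\end{theorem}

In view of Theorem~\ref{th:compress}, we need an equilibrium that follows a short path of small variation. To see where such a path comes from, fix $\gamma$ and suppose we look for a profile $z$ with $\Phi_z(\mu)\ge\eps$ for every $\mu$. Any candidate $z=(x,y)$ is refuted by its own product distribution, because $\Phi_z(x\times y)=0$. Each refutation adds a linear constraint on the remaining candidates. Once no candidate remains, the minimax theorem yields a mixture of the refuting distributions with small weighted regret.

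Suppose we always test the remaining candidate of maximum entropy. The candidate sets are convex and nested, so the distance $D$ between any two tested profiles is at most a constant times the drop in entropy between them. Entropy has range $O(\log N)$, and hence so does the variation.

This simple rule may take polynomially many steps in $1/\eps$. Two modifications make the number of steps logarithmic in $1/\eps$. We refute a whole multiplicative neighborhood of the candidate at once, by solving a small auxiliary game. We also add a logarithmic barrier to entropy, so that leaving this neighborhood counts as progress even in coordinates with tiny probability.

\begin{proposition}\label{pr:path}
Given a game, a rational $\gamma\in[0,1]$, and $\eps$, one can compute a path with
$$T=O\big(N^5\log N\cdot\log(N/\eps)\big)\qquad\text{and}\qquad V=O(\log N),$$
and a mixture $\mu$ that follows it and satisfies $R_\gamma(\mu)\le2\eps$. The algorithm is deterministic and runs in time polynomial in the encoding length of $(A,B,\gamma)$ and $\log(1/\eps)$.
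\end{proposition}

The proof is in Appendix~\ref{app:path}. To obtain the theorem, we only need to pass from weighted regret to the two individual regrets.

\begin{proof}[Proof of Theorem~\ref{th:main}]
For a given $\gamma$, apply Proposition~\ref{pr:path} and then Theorem~\ref{th:compress} with $W=\gamma A+(1-\gamma)B$. Since $\log(2T)=O(\log N+\log\log(1/\eps))$, the result $\mu_\gamma$ has the claimed order of sparsity. It satisfies $R_\gamma(\mu_\gamma)\le2\eps$.

Let $h(\gamma)=r_1(\mu_\gamma)-r_2(\mu_\gamma)$. If $h(0)\le0$, then $r_1(\mu_0)\le r_2(\mu_0)\le2\eps$ and we output $\mu_0$. Similarly, if $h(1)\ge0$, we output $\mu_1$. Otherwise, bisection finds $\gamma<\gamma'\le\gamma+\eps$ with $h(\gamma)>0\ge h(\gamma')$. This takes $O(\log(1/\eps))$ evaluations and needs no continuity of $h$.

Choose $p\in[0,1]$ with $p\,h(\gamma)+(1-p)h(\gamma')=0$. Then the number
$$\bar r=p\,r_k(\mu_\gamma)+(1-p)\,r_k(\mu_{\gamma'})$$
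is the same for $k=1$ and $k=2$. Averaging the two expressions with weights $\gamma$ and $1-\gamma$ gives
$$\bar r=p\,R_\gamma(\mu_\gamma)+(1-p)\,R_\gamma(\mu_{\gamma'})\le2\eps+(\gamma'-\gamma)\,|h(\gamma')|\le4\eps.$$
By convexity of the regrets, $p\mu_\gamma+(1-p)\mu_{\gamma'}$ is a $4\eps$-CCE. Running the procedure with $\eps/4$ completes the proof.
\end{proof}

Accuracy enters the sparsity bound only through $\log\log(1/\eps)$, which gives the following.

\begin{corollary}\label{cor:exp}
For every fixed $c\ge1$, a $2^{-N^c}$-CCE of sparsity $O(\log^5N)$ can be computed in polynomial time.
\end{corollary}

In particular, the PPAD-hardness of sparsity one cannot extend to sparsity $N^\delta$ for any $\delta>0$, unless all of PPAD can be solved in polynomial time. The corollary also shows that the welfare requirement is essential to the hardness result of \citet{aks2024a}.

\section{Extensions}\label{sec:ext}

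Theorem~\ref{th:main} does not determine the complexity of sparsities between $2$ and $O(\log^5N)$. We have not tried to optimize the exponent or the constants. However, the linear dependence on $V$ in Theorem~\ref{th:compress} is necessary. The path $z_t=(\delta_t,\delta_t)$, $t=1,\ldots,k$, has variation $4(k-1)$. If $W$ is the identity matrix, the uniform mixture along this path is the only distribution with its marginals and welfare $1$, and it needs $k$ components. Reaching constant sparsity by our route would therefore require a path of bounded variation, or an argument that changes the marginals.

Our mixtures may have very unequal weights. Accordingly, the theorem does not give a learning rule whose unweighted average play converges in polylogarithmically many rounds. Whether the same sparsity can be achieved efficiently with equal weights remains open.

Finally, the argument uses both the number of players and the coarseness of the equilibrium. With three players, the payoff from a deviation depends on the joint distribution of the other two. In a correlated equilibrium, it depends on the opponent's play conditional on a recommendation. In either case, re-correlating play changes the value of deviating, and preserving the marginals is no longer enough.

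\appendix

\section{Proof of Proposition~\ref{pr:block}}\label{app:block}

We use the following combination of Grothendieck's inequality with the deterministic constant-factor approximation of the $\infty\to1$ norm; see \citet{an2006} for both.

\begin{theorem}\label{th:AN}
There are an integer $K\ge1$ and a deterministic polynomial-time algorithm that, given a rational matrix $M$, returns signs $\sigma_i,\sigma'_j\in\{-1,1\}$ such that
$$\sum_{ij}M_{ij}\langle b_i,a_j\rangle\le K\sum_{ij}M_{ij}\sigma_i\sigma'_j$$
for all vectors $b_i,a_j$ of Euclidean norm at most $1$, in any dimension.
\end{theorem}

We set $\kappa=1/(768K)$ and $m=1/(288L)$.

\paragraph{Calm intervals.}
Index time by $I_0=\{0,\ldots,2^L-1\}$, and write $z_t=(x_t,y_t)$. Below, $I$ and $J$ range over the dyadic subintervals of $I_0$. Let $s(I)$ be the first point of $I$, and for $I\ne I_0$ let $\hat I$ be its parent. For a row $i$, define
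$$
\xi_J(i)=x_{s(J)}(i)-x_{s(\hat J)}(i),\qquad
\eta_J(i)=\frac{\xi_J(i)^2}{x_{s(J)}(i)+x_{s(\hat J)}(i)},\qquad
q_I(i)=\sum_{J\subsetneq I}\eta_J(i).
$$
For $t\in I$, telescoping gives
\begin{equation}\label{eq:chain}
x_t(i)-x_{s(I)}(i)=\sum_{J:\ t\in J\subsetneq I}\xi_J(i),
\end{equation}
a sum with at most $L$ terms.

Call $I$ \emph{calm} for $i$ if $L\,q_I(i)\le\kappa^2x_{s(I)}(i)$. Singletons are calm, so the maximal calm intervals for $i$ partition $I_0$. Let $P_I$ be the set of rows for which $I$ is a maximal calm interval. Let $d_I$ be the vector that equals $x_{s(I)}$ on $P_I$ and is zero elsewhere. Define sets of columns $Q_I$ and vectors $d'_I$ in the same way from the $y_t$.

\begin{lemma}\label{lm:calm}
The following statements hold, as do their counterparts for columns.
\begin{itemize}
\item[(i)] For each $I$, there are vectors $a_\omega$ and $b_i$ with $\|a_\omega\|\le\sqrt2$ and $\|b_i\|\le\sqrt8\,\kappa$ such that
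$$x^\omega(i)=d_I(i)\big(1+\langle a_\omega,b_i\rangle\big)\qquad\text{whenever }i\in P_I\text{ and }t(\omega)\in I.$$
In particular, $\frac12d_I(i)\le(1-4\kappa)d_I(i)\le x^\omega(i)\le2d_I(i)$ for such $i$ and $\omega$.
\item[(ii)] $\sum_{I\ne I_0}|d_I|\le m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix $i\in P_I$, and put $d=d_I(i)$ and $M=\max_{t\in I}x_t(i)$. Calmness gives
$$\sum_{J\subsetneq I}\xi_J(i)^2\le2M\,q_I(i)\le2\kappa^2Md/L.$$
By~\eqref{eq:chain} and the Cauchy--Schwarz inequality, $M-d\le\kappa\sqrt{2Md}$. Since $\kappa<1/2$, this forces $M\le2d$. Hence
\begin{equation}\label{eq:energy}
\sum_{J\subsetneq I}\xi_J(i)^2\le4\kappa^2d^2/L.
\end{equation}
If $d=0$, then $x^\omega(i)=0$ whenever $t(\omega)\in I$, and we take $b_i=0$. We ignore such rows from now on.

Let $c_i(\omega)=\big(x^\omega(i)-x_{t(\omega)}(i)\big)/d_I(i)$. Since $\mu$ follows the path and $M\le2d$, we have $|c_i(\omega)|\le2\kappa/N$. Define
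$$
a_\omega=\left(\Big(\frac{\mathbf 1\{t(\omega)\in J\}}{\sqrt L}\Big)_{J\subsetneq I},\ \Big(\frac{c_k(\omega)}{2\kappa}\Big)_{k}\right),
\qquad
b_i=\left(\Big(\frac{\sqrt L\,\xi_J(i)}{d_I(i)}\Big)_{J\subsetneq I},\ \big(2\kappa\,\mathbf 1\{k=i\}\big)_{k}\right),
$$
where $k$ ranges over the remaining rows of $P_I$. Then $\|a_\omega\|^2\le1+1/N\le2$, and $\|b_i\|^2\le8\kappa^2$ by~\eqref{eq:energy}. The claimed identity follows from~\eqref{eq:chain}.

(ii) Consider the intervals $J$ of one fixed length. We have $\xi_J=0$ for left children. For right children, the pairs $(s(\hat J),s(J))$ are disjoint consecutive pairs of a single increasing sequence. Hence $\sum_J\sum_i\eta_J(i)\le V$ for each length. There are $L$ lengths below $2^L$, and each $J$ has at most $L$ strict ancestors, so
\begin{equation}\label{eq:totalq}
\sum_I\sum_iq_I(i)\le L^2V.
\end{equation}
Let $I\ne I_0$ and $i\in P_I$. The parent $\hat I$ is not calm for $i$, so $x_{s(\hat I)}(i)<Lq_{\hat I}(i)/\kappa^2$. All numbers $a,b\ge0$ satisfy $a\le2b+6(a-b)^2/(a+b)$, because the last term is at least $a$ when $a\ge2b$. Therefore
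$$d_I(i)\le2x_{s(\hat I)}(i)+6\eta_I(i)\le3L\,q_{\hat I}(i)/\kappa^2.$$
Each parent has two children. Summing and using~\eqref{eq:totalq} gives $\sum_{I\ne I_0}|d_I|\le6L^3V/\kappa^2\le m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:block}]
Let $X,Y$ be the marginals of $\mu$.

\emph{The reference profile.} Since $x_0=\sum_{I\ni0}d_I$, Lemma~\ref{lm:calm}(ii) gives $|d_{I_0}|\ge1-m$. Put $\bar x=d_{I_0}/|d_{I_0}|$ and $\bar y=d'_{I_0}/|d'_{I_0}|$, and let $E$ be the excess~\eqref{eq:excess}. By Lemma~\ref{lm:calm}(i),
$$X\ge(1-4\kappa)(1-m)\bar x\ge\tfrac34\bar x,$$
and similarly $Y\ge\frac34\bar y$. By Lemma~\ref{lm:complete}, it suffices to find a rectangle $f$ with marginals at most $X/3$ and $Y/3$ such that $E(f)\ge E(\mu)$. Call a rectangle with such marginals \emph{admissible}.

\emph{Splitting the excess.} Fix $\omega$ and a cell $(i,j)$. There is exactly one $I\ni t(\omega)$ with $i\in P_I$, and exactly one $J\ni t(\omega)$ with $j\in Q_J$. These intervals are nested. Accordingly, write $E(\mu)=S+S'$, where $S$ collects the terms with $J\subseteq I$ and $S'$ collects those with $I\subsetneq J$. We first bound $S$.

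For an interval $I$ and $\omega$ with $t(\omega)\in I$, let $w_I^\omega$ be the restriction of $y^\omega$ to the union of the sets $Q_J$ with $t(\omega)\in J\subseteq I$. Put
$$\lambda(I)=\sum_{t(\omega)\in I}\lambda_\omega,\qquad w_I=\sum_{t(\omega)\in I}\lambda_\omega w_I^\omega\le Y.$$
Then $S=\sum_IS_I$, where
$$S_I=\sum_{t(\omega)\in I}\lambda_\omega\sum_{i\in P_I}\sum_jE_{ij}\,x^\omega(i)\,w_I^\omega(j).$$
If $d_I=0$ or $w_I=0$, then $S_I=0$, and we discard $I$. Otherwise, Lemma~\ref{lm:calm}(i) gives
$$S_I=E(d_I,w_I)+\sum_{ij}E_{ij}\,d_I(i)\,w_I(j)\,\langle b_i,\bar a_j\rangle,$$
where $\bar a_j=\sum_\omega\lambda_\omega w_I^\omega(j)a_\omega/w_I(j)$ for $w_I(j)>0$. Each $\bar a_j$ is a convex combination of the $a_\omega$, so $\|\bar a_j\|\le\sqrt2$.

Apply Theorem~\ref{th:AN} to the matrix with entries $E_{ij}d_I(i)w_I(j)$. The resulting signs split the vectors as $d_I=d_I^++d_I^-$ and $w_I=w_I^++w_I^-$. Since $\sqrt2\cdot\sqrt8\,\kappa\cdot K=1/192$, we obtain
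\begin{equation}\label{eq:SI}
S_I\le E(d_I,w_I)+\frac1{192}\Big(E(d_I^+,w_I^+)+E(d_I^-,w_I^-)-E(d_I^+,w_I^-)-E(d_I^-,w_I^+)\Big).
\end{equation}

\emph{Candidate rectangles.} Let $n_I=|d_I|+|w_I|/\lambda(I)$. The four rectangles
$$\frac{u\times v}{6n_I},\qquad u\in\{d_I^+,d_I^-\},\quad v\in\{w_I^+,w_I^-\},$$
are admissible. Indeed, the column marginal is at most $w_I/6\le Y/3$. The row marginal is at most $\lambda(I)d_I/6$, which is at most $X/3$ because $X\ge\lambda(I)d_I/2$ by Lemma~\ref{lm:calm}(i).

Among all these rectangles, over all $I$, together with the zero rectangle, let $g\ge0$ be the largest excess. Then $E(u,v)\le6n_Ig$ for each of the four pairs.

\emph{The interval $I_0$.} Here $d_{I_0}$ is proportional to $\bar x$, so $E(d_{I_0}^+,v)=-E(d_{I_0}^-,v)$ for every $v$. The first term of~\eqref{eq:SI} vanishes, and the bracket equals $2E(d^+_{I_0},w^+_{I_0})+2E(d^-_{I_0},w^-_{I_0})$. As $n_{I_0}\le2$,
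$$S_{I_0}\le\frac{4\cdot12g}{192}=\frac g4.$$

\emph{The other intervals.} The right-hand side of~\eqref{eq:SI} is a combination of the four numbers $E(u,v)$ with positive coefficients $1\pm\frac1{192}$ that sum to $4$. Hence $S_I\le24\,n_Ig$. By Lemma~\ref{lm:calm}(i) for columns,
$$\frac{|w_I|}{\lambda(I)}\le\max_\omega|w_I^\omega|\le2\sum_{J\subseteq I}|d'_J|.$$
Each $J$ is contained in at most $L$ intervals $I\ne I_0$. Lemma~\ref{lm:calm}(ii) therefore gives $\sum_{I\ne I_0}n_I\le m+2Lm\le3Lm$, and so
$$\sum_{I\ne I_0}S_I\le72Lm\,g=\frac g4.$$

\emph{Conclusion.} We have shown that $S\le g/2$. The same argument applies to $S'$ with rows and columns exchanged; requiring strict inclusion of the intervals only shrinks the vectors that play the role of $w_I^\omega$. It gives an admissible rectangle of excess $g'\ge0$ with $S'\le g'/2$. Thus $E(\mu)\le\max\{g,g'\}$, and the better of the two rectangles is the required $f$.

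There are fewer than $2^{L+1}$ intervals, and each requires rational arithmetic and two calls to the algorithm of Theorem~\ref{th:AN}. The vectors $a_\omega$ and $b_i$ appear only in the analysis. Hence the construction takes polynomial time.
\end{proof}

\section{Proof of Proposition~\ref{pr:path}}\label{app:path}

We first show how to refute a neighborhood of a profile at once. Put $r=\kappa/N$ and $\rho=r/N$.

\begin{lemma}\label{lm:local}
Given a rational fully mixed profile $z=(x,y)$, one can compute in polynomial time a mixture $\nu$ of at most $4N^2$ products with two properties.
\begin{itemize}
\item[(i)] Each component $(x',y')$ satisfies $(1-r)z\le(x',y')\le(1+r)z$.
\item[(ii)] $\Phi_{z'}(\nu)\le0$ for every mixed profile $z'$ with $(1-\rho)z\le z'\le(1+\rho)z$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the $2N$ mixed strategies $x\pm r\,x_i(\delta_i-x)$, $i=1,\ldots,N$. Each lies between $(1-r)x$ and $(1+r)x$. For any mixed strategy $x'$,
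$$x'-x=\sum_i\frac{x_i'-x_i}{r\,x_i}\cdot r\,x_i(\delta_i-x).$$
If $|x'_i-x_i|\le\rho x_i$ for all $i$, the absolute values of the coefficients sum to at most $1$. Hence $x'$ lies in the convex hull of the $2N$ strategies.

Define $2N$ strategies around $y$ in the same way, and consider the $2N\times2N$ game in which these strategies are the actions. It has an exact CCE, which can be found by linear programming. Let $\nu$ be the induced mixture of products. Neither player gains by deviating from $\nu$ to one of her $2N$ strategies, and so neither gains by deviating to a point in their convex hull. This gives (ii).
\end{proof}

We also use a standard consequence of the ellipsoid method \citep{gls1988}. Suppose that a function is convex and Lipschitz near a nonempty rational polytope, and can be evaluated to any precision in polynomial time. Then a point of the polytope whose value is within $\delta$ of the minimum can be found in time polynomial in the description length of the data and $\log(1/\delta)$.

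\begin{proof}[Proof of Proposition~\ref{pr:path}]
Let $Z$ be the polytope of mixed profiles with all $2N$ coordinates at least $\eps/N$. Put $\beta=1/\big(N\lceil\log_2(N/\eps)\rceil\big)$ and
$$\Psi(z)=\sum_{k=1}^{2N}\big(z(k)\ln z(k)-\beta\ln z(k)\big).$$
On $Z$, the first terms sum to a number in $[-2\ln N,0]$ and the second terms to a number in $[0,2]$. So the range of $\Psi$ is at most $H=2\lceil\log_2N\rceil+2$. Let
$$T_0=1+\frac{100H}{\beta\rho^2},\qquad \theta=\frac1{T_0}\le\frac\rho4.$$

\emph{The algorithm.} Start with $Z_1=Z$. While $Z_t$ is nonempty, let $z_t^*$ be the minimizer of $\Psi$ on $Z_t$, with value $\Psi_t$, and proceed as follows.
\begin{enumerate}
\item Compute a mixed profile $z_t$ with $(1-\theta)z_t^*\le z_t\le(1+\theta)z_t^*$ whose coordinates are multiples of $1/G$, where $G=\lceil2N/(\theta\eps)\rceil$.
\item Apply Lemma~\ref{lm:local} to $z_t$, and call the result $\nu_t$.
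\item Set $Z_{t+1}=\{z\in Z_t:\ \Phi_z(\nu_t)\ge\eps\}$.
\end{enumerate}
Let $T$ be the last $t$ with $Z_t\ne\emptyset$.

\emph{A convexity estimate.} The second derivative of $s\ln s-\beta\ln s$ is $1/s+\beta/s^2$. Between two positive numbers $a$ and $b$, it is at least $1/(a+b)+\beta/(a+b)^2$. For $z\in Z_t$, the midpoint of $z$ and $z_t^*$ lies in $Z_t$, so its value is at least $\Psi_t$. Comparing it with the average of $\Psi(z)$ and $\Psi_t$ gives
\begin{equation}\label{eq:strong}
\Psi(z)-\Psi_t\ \ge\ \frac14D(z,z_t^*)+\frac\beta4\sum_k\left(\frac{z(k)-z_t^*(k)}{z(k)+z_t^*(k)}\right)^2\qquad\text{for all }z\in Z_t.
\end{equation}

\emph{Length of the path.} Suppose that $Z_{t+1}\ne\emptyset$. Since $\Phi_{z^*_{t+1}}(\nu_t)\ge\eps>0$, Lemma~\ref{lm:local}(ii) gives a coordinate $k$ with $|z^*_{t+1}(k)-z_t(k)|>\rho z_t(k)$. Writing $a=z^*_{t+1}(k)$ and $b=z^*_t(k)$, we get
$$|a-b|\ge\big(\rho(1-\theta)-\theta\big)b\ge\frac\rho2\,b,
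\qquad\text{and so}\qquad
\frac{|a-b|}{a+b}\ge\frac{|a-b|}{2b+|a-b|}\ge\frac\rho5.$$
By~\eqref{eq:strong}, $\Psi_{t+1}-\Psi_t\ge\beta\rho^2/100$. Thus $T\le T_0=O\big(N^5\log N\cdot\log(N/\eps)\big)$.

\emph{Variation of the path.} For $s<t$ we have $z_t^*\in Z_s$, so~\eqref{eq:strong} gives $D(z_s^*,z_t^*)\le4(\Psi_t-\Psi_s)$. Also, $D(z_t,z_t^*)\le2\theta^2$. The function $D(u,u')$ lies between $\|\sqrt u-\sqrt{u'}\|^2$ and twice that amount, where square roots are coordinatewise. The triangle inequality therefore yields
$$D(z_s,z_t)\le6\big(D(z_s,z_s^*)+D(z_s^*,z_t^*)+D(z_t^*,z_t)\big)\le24(\Psi_t-\Psi_s)+24\theta^2.$$
Summing along any subsequence gives $V\le24H+24=O(\log N)$.

\emph{The mixture.} Since $Z_{T+1}$ is empty, $\max_{z\in Z}\min_{t\le T}\Phi_z(\nu_t)<\eps$. By linear programming duality, we can compute weights $\lambda_t$ such that $\mu=\sum_t\lambda_t\nu_t$ satisfies $\Phi_z(\mu)\le\eps$ for every $z\in Z$. By Lemma~\ref{lm:local}(i), $\mu$ follows the path $z_1,\ldots,z_T$.

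Any mixed profile can be moved into $Z$ by mixing it with the uniform profile with weight $\eps$. As payoffs lie in $[0,1]$, this changes $\Phi_z(\mu)$ by at most $\eps$. Hence $R_\gamma(\mu)\le2\eps$.

\emph{Running time.} To carry out step~1, minimize $\Psi$ on $Z_t$ up to an error of $\beta\theta^2/100$. By~\eqref{eq:strong}, each coordinate of the output is within a factor $1\pm\theta/2$ of the corresponding coordinate of $z_t^*$. Round both strategies to probability vectors with denominator $G$, moving each coordinate by at most $1/G$. Since $1/G\le\theta\eps/(2N)\le\theta z_t^*(k)/2$, the result has the required accuracy.

All the $z_t$ have the same denominator, so the encoding length of each $\nu_t$ is bounded by one polynomial that does not depend on $t$. Each $Z_t$ is thus described by polynomially many inequalities of polynomial size, and its emptiness can be tested by linear programming. With at most $T_0$ iterations, the total running time is polynomial.
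\end{proof}

\end{document}
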